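\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Kons}{\mathrm{Konts}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{ssthm}{Theorem \ref{ss}}
\newtheorem*{limthm}{Theorem \ref{limit}}

\title{The Vassiliev and Sinha Spectral Sequences\\ and Their Common Limit}
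\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture that the Vassiliev and Sinha spectral sequences for long knots in $\R^m$ are isomorphic. The isomorphism holds from Vassiliev's first page on, for all $m\ge3$ and all coefficients, and it respects the maps to the cohomology of the knot space. We then determine the limit of both sequences for classical knots. Over any field, it is the algebra of polynomial cohomology classes of the Goodwillie--Weiss tower.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two general methods for producing cohomology classes of the space $\Emb_m$ of long knots in $\R^m$. Vassiliev \cite{Vas} resolves the set of singular knots, filters the resolution by the complexity of the singularities, and applies Alexander duality. For $m=3$, the degree zero part of his spectral sequence is the theory of finite type invariants. Sinha \cite{Sin06,Sin09} starts from the Goodwillie--Weiss tower $\Emb_m\to T_n$ and models it by a cosimplicial space of configurations. His spectral sequence is accessible through the little disks operads, and most recent progress has been made on this side.

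Turchin \cite{Tur07} identified Vassiliev's first page with Sinha's second page. The two sequences are conjectured to agree from there on; see \cite[Section 1]{MS}. Over $\mathbb Q$ and for $m\ge4$ they do, because both collapse \cite{LTV}. Voli\'c \cite{Vol} compared the two theories rationally in degree zero. Recently Moriya \cite{Mor} proved that, for $m=3$ and field coefficients, the two $E_\infty$-pages are abstractly isomorphic. He conjectured that his isomorphism is compatible with the maps to $H^*(\Emb_3)$. The higher differentials cannot be ignored: using Marino's Fox--Neuwirth model \cite{Mar}, Marino and Salvatore \cite{MS} found a non-zero one modulo $2$.

Our first result proves the conjectured isomorphism, together with a compatibility of the kind Moriya asks for.

\begin{ssthm}
Let $m\ge3$ and let $A$ be an abelian group. For all $r\ge1$ there are isomorphisms
\[
{}^V\!E_r^{-i,\,j}(A)\;\cong\;{}^S\!E_{r(m-1)+1}^{\,j-mi,\ i(m-1)}(A),
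\]
which carry $d_r$ to $d_{r(m-1)+1}$ and are compatible with passage to the next page. The same holds in homology. The limits of the two cohomology sequences are isomorphic as filtered groups over $H^*(\Emb_m;A)$.
\end{ssthm}

For $m\ge4$ the limit is $H^*(\Emb_m;A)$. For classical knots, Marino and Salvatore point out that even a candidate for the limit is missing \cite[Section 2.3]{MS}. The convergence theorems of Bousfield \cite{Bou} and Shipley \cite{Shi} do not apply, since the stages $T_n$ have infinitely many components. These stages are double loop spaces, so $\pi_0T_n$ acts on $H^*(T_n;k)$ by translation. Call a class \emph{polynomial} if a power of the augmentation ideal of $k[\pi_0T_n]$ annihilates it. Write $\Poly^*(T_n;k)$ for the algebra of polynomial classes.

\begin{limthm}
Let $m=3$ and let $k$ be a field. The Vassiliev and Sinha cohomology spectral sequences converge to
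\[
\colim_n\ \Poly^*(T_n;k).
\]
A class in $H^*(\Emb_3;k)$, of any degree, has finite Vassiliev order if and only if it is pulled back from a polynomial class on some $T_n$.
\end{limthm}

The comparison lets results pass between the two theories (Section \ref{consequences}). Vassiliev's sequence is multiplicative, and it is a direct summand of the Fox--Neuwirth spectral sequence of \cite{Mar}. Its differential $d^r$ vanishes $p$-locally unless $p-1$ divides $r$. In the other direction, Smith theory on the discriminant shows that collapse propagates upwards in the ambient dimension. We do not decide whether the sequences collapse in positive characteristic for $m\ge4$, but we reduce collapse in all these dimensions to the cases $m=4$ and $m=5$.

Here is the idea of the comparison. Vassiliev's construction makes sense on any closed subset $K$ of the line, by recording only the singularities that occur in $K$. A singularity of complexity $i$ involves at most $2i$ points, so it misses one of any $2i+1$ disjoint holes. The $i$-th stage of the resolution is therefore determined by its values on punctured lines. On a punctured line, all singular points can be slid to the ends of the intervals. What remains is the resolution of a finite subspace arrangement, and there \emph{the filtration by complexity is the filtration by homological degree}. A filtration by degree is automatically functorial, so the two theories can be matched without constructing an explicit map between them.

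Punctured knots are due to Goodwillie and are also the starting point of \cite{Vol,Mor}. The calculation for finite arrangements is the one behind the Goresky--MacPherson formula; see \cite{ZZ}. The filtration of configuration spaces by homological degree is used in \cite{ALV}, in connection with orthogonal calculus.

For the second theorem, we apply the double delooping of Dwyer--Hess \cite{DH} and Turchin \cite{Tur14} to cochain algebras. This turns the limit into a double bar construction on the cochains of a simply connected space. Polynomial classes then appear for the same reason that nilpotent completions appear in Dwyer's work on the Eilenberg--Moore spectral sequence \cite{Dw75}.

\section{Background and Notation}

Throughout, $m\ge3$. Fibres, totalizations and relative tensor products are derived. We write $\tau_{\le q}$ for the truncation of a chain complex that keeps its homology in degrees $\le q$.

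\subsection{The resolved discriminant}

Let $\Psi=\{(s,t)\in\R^2:s\le t\}$. For $\psi=(s,t)\in\Psi$ and a smooth function $f$, put
\[
\delta_\psi(f)=\int_0^1 f'(s+u(t-s))\,du .
\]
This is a difference quotient if $s<t$, and a derivative if $s=t$. A map $f:\R\to\R^m$ is \emph{singular at} $\psi$ if $\delta_\psi(f)=0$.

\begin{definition}
A \emph{weighted diagram} is a finitely supported probability measure $\mu$ on $\Psi$. Its \emph{points} are the coordinates of its atoms. Let $H_\mu$ be the span of the functionals $\delta_\psi$, where $\psi$ runs over the atoms. The \emph{complexity} of $\mu$ is $c(\mu)=\dim H_\mu$.

For closed $K\subset\R$, let $Z_i(K)$ be the space of weighted diagrams with points in $K$ and complexity at most $i$, with the weak topology. Put $Z_i^\circ(K)=Z_i(K)\setminus Z_{i-1}(K)$.
\end{definition}

The off-diagonal atoms of $\mu$ form a graph. The number $c(\mu)$ is the number of edges in a spanning forest of this graph plus the number of diagonal atoms, which is Vassiliev's complexity. A set of atoms giving a basis of $H_\mu$ involves every point of $\mu$. Hence
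\begin{equation}\label{points}
\mu\text{ has at most }2c(\mu)\text{ points.}
\end{equation}

\begin{definition}
Fix a vector $e\neq0$ in $\R^m$. An \emph{approximation} is a finite-dimensional affine space $\Gamma$ of smooth maps $\R\to\R^m$ such that, locally uniformly in $f\in\Gamma$, the function $\langle f',e\rangle$ is bounded below by a positive constant outside a compact set. It is \emph{$i$-ample} if the evaluation map $\Gamma\to\Hom(H_\mu,\R^m)$ is onto whenever $c(\mu)\le i$.

Let $\Sigma^\Gamma(K)\subset\Gamma$ be the set of maps that are singular at some $\psi\in\Psi\cap K^2$, and put
\[
\sigma_i^\Gamma(K)=\{(f,\mu)\in\Gamma\times Z_i(K): f\text{ is singular at every atom of }\mu\}.
\]
We denote the projection to $\Gamma$ by $\pi$.
\end{definition}

Vassiliev's generic spaces of polynomial maps are approximations, and they are $i$-ample once their dimension is large enough \cite{Vas}, \cite[Section 2.3]{Mor}. For these spaces, $\sigma_i^\Gamma(\R)$ is the $i$-th term of his simplicial resolution. He embeds $\Psi$ generically in a Euclidean space and represents $\mu$ by its barycentre.

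The filtration of $\sigma^\Gamma_i(\R)$ gives a spectral sequence in Borel--Moore homology with
\[
E_1^{-i,j}=H^{BM}_{\dim\Gamma-1-(j-i)}\big(\sigma_i^\Gamma(\R)\setminus\sigma_{i-1}^\Gamma(\R);A\big).
\]
We add a copy of $A$ in bidegree $(0,0)$ to account for the unit. The part of complexity at most $i$ stabilizes when $\Gamma$ is $i$-ample; we reprove this in Lemma \ref{layers}. The stable sequence is the \emph{Vassiliev spectral sequence} ${}^V\!E_r(A)$.

\subsection{Kontsevich spaces and punctured knots}

Let $\Kons_m(n)$ be the closure of the image of $\Conf_n(\R^m)$ in $(S^{m-1})^{\binom n2}$ under the directions $u_{ab}$, $a<b$, between pairs of points. These spaces form a multiplicative operad, and hence a cosimplicial space \cite{Sin06}. It models long knots modulo immersions.

To model $\Emb_m$ itself, one adds a tangent vector $u_{aa}$ at each point:
\[
\Kons'_m(n)=\Kons_m(n)\times(S^{m-1})^n .
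\]
An inner coface doubles the point $a$ in the direction $u_{aa}$. An outer coface adds a point at infinity, with all new coordinates equal to the base point of $S^{m-1}$. Setting every $u_{aa}$ equal to the base point defines a cosimplicial map $\Kons_m\to\Kons_m'$.

The \emph{Sinha spectral sequence} ${}^S\!E_r(A)$ is that of the bicomplex $C^*(\Kons'_m(\bullet);A)$, with $H^q(\Kons'_m(p);A)$ contributing to bidegree $(-p,q)$. The homology of $\Kons'_m(p)$ is free and lies in degrees divisible by $m-1$. So only the differentials $d_{r(m-1)+1}$ can be non-zero. We put $T_n=\Tot_n\Kons'_m$.

Fix open intervals $J_0<J_1<\cdots$ in $(0,1)$ with disjoint closures. For a finite set $S\subset\mathbb N$, let $K_S=\R\setminus\bigcup_{s\in S}J_s$. Let $Q_S$ be the set of left endpoints of the bounded components of $K_S$. Write $\Emb(K_S)$ for the space of embeddings $K_S\to\R^m$ that are standard near infinity.

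\begin{theorem}[Sinha \cite{Sin09,Sin06}; see also \cite{Sal}]\label{sinha}
Let $S$ range over non-empty finite subsets of $\mathbb N$.
\begin{enumerate}
\item Taking values and derivatives at $Q_S$ is a weak equivalence
\[
\Emb(K_S)\to\Conf_{|S|-1}(\R^m)\times(\R^m\setminus0)^{|S|-1}.
\]
\item The diagrams $S\mapsto\Emb(K_S)$ and $S\mapsto\Kons'_m(|S|-1)$ are related by a zig-zag of natural weak equivalences.
\item For a cosimplicial space or chain complex $X^\bullet$, there is a natural equivalence
\[
\Tot_nX^\bullet\simeq\holim_{\emptyset\ne S\subset\{0,\dots,n\}}X^{|S|-1}.
\]
\end{enumerate}
\end{theorem}

Restricting a knot to the sets $K_S$ thus gives the evaluation maps $\Emb_m\to T_n$.

\section{Spaces of Weighted Diagrams}

This section contains the geometry needed for the comparison. The ambient dimension plays no role in it.

\subsection{The bundle of conditions}

\begin{lemma}\label{bundle}
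The complexity is lower semicontinuous. The space $Z_i^\circ(K)$ is locally compact, and the spaces $H_\mu$ form a vector bundle of rank $i$ over it. The map $\pi:\sigma_i^\Gamma(K)\to\Gamma$ is proper.
\end{lemma}

\begin{proof}
Let $\psi_1,\dots,\psi_i$ be atoms of $\mu$ giving a basis of $H_\mu$. Every $\mu'$ close to $\mu$ has atoms close to each $\psi_a$. Since $\delta_\psi$ is continuous in $\psi$, these atoms give $i$ independent functionals. This proves semicontinuity. Together with \eqref{points}, it shows that $Z_i(K)$ is compact when $K$ is compact.

If also $c(\mu')\le i$, those atoms give a basis of $H_{\mu'}$, so all points of $\mu'$ are close to points of $\mu$. A neighbourhood of $\mu$ therefore lies in $Z_i(K')$ for a compact $K'\subset K$, which gives local compactness. Choose bump functions $\rho_a$ on $\Psi$ concentrated near $\psi_a$. The functionals $\int\rho_a(\psi)\delta_\psi\,d\mu'(\psi)$ then form a continuous local frame of $H$.

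Each atom of a limit of diagrams is a limit of atoms, so $\sigma_i^\Gamma(K)$ is closed in $\Gamma\times Z_i(K)$. The condition at infinity confines the singularities of a compact family of maps to a compact subset of $\Psi$. Hence $\pi$ is proper.
\end{proof}

We write $o$ for the orientation local system of $H$.

\subsection{The sliding lemma}

\begin{lemma}[Sliding]\label{sliding}
Let $S\ne\emptyset$, and let $\mathcal L$ be a local system on $Z_i^\circ(K_S)$. Then restriction is an isomorphism
\[
H_c^*(Z_i^\circ(K_S);\mathcal L)\to H_c^*(Z_i^\circ(Q_S);\mathcal L).
\]
\end{lemma}

\begin{proof}
We pass from $K_S$ to $Q_S$ in finitely many steps $K\supset K\setminus I$. Here $I$ is either the part $(a,b]$ of a bounded component $[a,b]$, or one of the two half-lines. Let $U\subset Z_i^\circ(K)$ be the open set of diagrams having a point in $I$. It suffices to show that $H_c^*(U;\mathcal L)=0$.

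The number of points of a diagram is lower semicontinuous and at most $2i$. It gives a finite filtration of $U$ by closed subsets. The stratum with exactly $\ell$ points is a product $C_\ell\times Y_\ell$. The first factor is the space of configurations $t_1<\dots<t_\ell$ in $K$ that meet $I$. The second is the space of weighted diagrams of complexity $i$ whose set of points is $\{1,\dots,\ell\}$.

Split $C_\ell$ into open and closed pieces according to the number of points in each component of $K$. Suppose $I=(a,b]$ or $I=(-\infty,b]$. Once the other points are fixed, the last point in $I$ ranges over $(t,b]$. Here $t$ is the preceding point of the same component, or the lower end of $I$ if there is no such point. If $I=[a,\infty)$, the first point in $I$ likewise ranges over a half-open interval.

Each piece of each stratum is therefore homeomorphic to $X\times(0,1]$ for some locally compact $X$. A local system on $(0,1]$ has no compactly supported cohomology. Pushing forward to $X$ with proper supports shows that the same holds on $X\times(0,1]$.
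\end{proof}

\subsection{Diagrams on a finite set}

\begin{lemma}\label{finite}
If $Q\subset\R$ is finite and $i\ge1$, then $H_c^*(Z_i^\circ(Q);o^{\otimes m})$ is concentrated in degree $i-1$.
\end{lemma}

\begin{proof}
The functionals $\delta_\psi$ with $\psi\in\Psi\cap Q^2$ define a finite simple matroid. The space $Z_i^\circ(Q)$ is the disjoint union, over the flats $F$ of rank $i$, of the spaces $\Delta^F\setminus N_F$. Here $\Delta^F$ is the simplex on $F$, and $N_F$ is the subcomplex of subsets that do not span $F$. The bundle $H$ is constant on each piece, so the piece contributes $\widetilde H^{*-1}(N_F)$.

The complex $N_F$ is the crosscut complex of the lattice of flats of $F$, which is a geometric lattice of rank $i$. By Folkman's theorem \cite{Fol}, its reduced homology is free and concentrated in degree $i-2$.
\end{proof}

\section{From Vassiliev to Sinha}

\subsection{The Vassiliev tower}

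We need a form of Alexander duality that is functorial in $\Gamma$, $K$ and $i$. Let $\D_\Gamma$ be the complex of sheaves on $\Gamma$ associated to $U\mapsto C_*(\Gamma,\Gamma\setminus U)$. It is a model for the orientation sheaf placed in homological degree $\dim\Gamma$. An inclusion $\iota:\Gamma\subset\Gamma'$ induces a map $\iota_*\D_\Gamma\to\D_{\Gamma'}$.

Write $C_c(X;\mathcal F)$ for the derived sections of $\mathcal F$ with compact support. We compute them by Godement resolutions and grade them homologically. For open $U\subset\Gamma$, the natural map $C_*(U)\to C_c(U;\D_\Gamma)$ is a quasi-isomorphism. See \cite{Bre} for the sheaf theory used here.

\begin{definition}
Put
\[
V_i^\Gamma(K)=\fib\Big(C_c(\Gamma;\D_\Gamma)\to C_c(\sigma_i^\Gamma(K);\pi^*\D_\Gamma)\Big),
\qquad
L_i^\Gamma(K)=\fib\big(V_i^\Gamma(K)\to V_{i-1}^\Gamma(K)\big).
\]
\end{definition}

These complexes are covariant in $\Gamma$ and contravariant in $K$, and $V_0^\Gamma(K)\simeq\Z$. A chain that avoids $\Sigma^\Gamma(K)$ pulls back to zero on $\sigma_i^\Gamma(K)$. This gives a natural map
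\begin{equation}\label{alex}
C_*(\Gamma\setminus\Sigma^\Gamma(K))\to V_i^\Gamma(K).
\end{equation}
Borel--Moore chains are dual to compactly supported cochains. Applying derived $\Hom(-,A)$ to the tower $V^\Gamma_\bullet(\R)$ therefore gives Vassiliev's filtered complex. The dual of \eqref{alex} sends a cycle of the resolution to its linking class.

\begin{lemma}\label{layers}
Let $\Gamma$ be $i$-ample, with $i\ge1$. Then, naturally in $K$,
\[
H_d(L_i^\Gamma(K))\cong H_c^{mi-1-d}(Z_i^\circ(K);o^{\otimes m}).
\]
For every approximation $\Gamma'\supset\Gamma$, the map $V_i^\Gamma(K)\to V_i^{\Gamma'}(K)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The complex $L_i^\Gamma(K)$ is the desuspension of $C_c(\sigma_i^\Gamma(K)\setminus\sigma_{i-1}^\Gamma(K);\pi^*\D_\Gamma)$. By Lemma \ref{bundle} and ampleness, this stratum is an affine subbundle of $\Gamma\times Z_i^\circ(K)$, with normal bundle $\Hom(H,\R^m)$. Let $\Gamma_\mu\subset\Gamma$ be its fibre over $\mu$.

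Push $\pi^*\D_\Gamma$ forward to $Z_i^\circ(K)$ with proper supports. The stalk at $\mu$ is $C_*(\Gamma,\Gamma\setminus\Gamma_\mu)$, so the result is $o^{\otimes m}$ in homological degree $mi$. This gives the formula. The inclusion $\Gamma\subset\Gamma'$ is an isomorphism on normal bundles, hence on these stalks. The last assertion follows by induction on $i$.
\end{proof}

Fix an approximation $\Gamma_0$. Consider the directed family of approximations $\Gamma=\Gamma_0+W\otimes\R^m$, where $W$ runs over finite-dimensional spaces of Schwartz functions. By Hermite interpolation, $\Gamma$ is $i$-ample if $W$ contains $t^ae^{-t^2}$ for $0\le a<4i$. Put
\[
V_i(K)=\colim_\Gamma V_i^\Gamma(K),\qquad E(K)=\colim_\Gamma\big(\Gamma\setminus\Sigma^\Gamma(K)\big).
\]
If $\Gamma_0$ is $i$-ample, Lemma \ref{layers} identifies the first $i$ stages of $V_\bullet(\R)$ with those of $V_\bullet^{\Gamma_0}(\R)$. So the tower $V_\bullet(\R)$ yields the stable Vassiliev spectral sequence. Everything below is natural under enlarging $\Gamma_0$. It is also natural under reparametrizing the line together with the holes $J_s$, which is how Vassiliev includes one polynomial space in the next.

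The diagram $S\mapsto E(K_S)$, including $S=\emptyset$, is naturally equivalent to $S\mapsto\Emb(K_S)$, by the usual approximation argument. Both map to the space of embeddings of $K_S$ for which $\langle f',e\rangle$ is bounded below by a positive constant near infinity. In a compact family of such embeddings, the ends can be straightened or made to agree with a given element of $\Gamma_0$. Extensions over the holes form a convex set. Finally, being an embedding is an open condition, so a compact family can be moved linearly into some $\Gamma$. These constructions also work relative to the boundary of a disc, so both maps are weak equivalences.

The maps \eqref{alex} now give $C_*(E(K))\to V_i(K)$. A class in $H^*(\Emb_m;A)$ has \emph{order at most $i$} if it comes from $H^*(V_i(\R);A)$.

\subsection{Complexity and degree}

\begin{lemma}\label{truncation}
Let $S\ne\emptyset$. The homology of $V_i(K_S)$ vanishes in degrees above $i(m-1)$. The map $C_*(E(K_S))\to V_i(K_S)$ is a homology isomorphism in degrees at most $i(m-1)$.
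\end{lemma}

\begin{proof}
Put $Q=Q_S$ and consider the square
\[
\begin{array}{ccc}
C_*(E(K_S))&\longrightarrow&V_i(K_S)\\
\downarrow&&\downarrow\\
C_*(E(Q))&\longrightarrow&V_i(Q).
\end{array}
\]
The space $E(Q)$ consists of the maps with distinct values and non-zero derivatives on $Q$. So the left arrow is a quasi-isomorphism by Theorem \ref{sinha}(1). The right arrow is one by Lemmas \ref{layers} and \ref{sliding}. It remains to treat the lower arrow.

Take $N\ge\max(i,2|Q|)$, so that every diagram on $Q$ has complexity at most $N$. Then $\sigma_N^\Gamma(Q)\to\Sigma^\Gamma(Q)$ is a proper surjection whose fibres are simplices. By proper base change,
\[
V_N^\Gamma(Q)\simeq\fib\big(C_c(\Gamma;\D_\Gamma)\to C_c(\Sigma^\Gamma(Q);\D_\Gamma)\big)\simeq C_*(\Gamma\setminus\Sigma^\Gamma(Q)).
\]
Hence $C_*(E(Q))\simeq V_N(Q)$. By Lemmas \ref{layers} and \ref{finite}, the $j$-th layer of $V_\bullet(Q)$ has homology only in degree
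\[
mj-1-(j-1)=j(m-1).
\]
Thus $V_i(Q)$ has homology in degrees $\le i(m-1)$, while the fibre of $V_N(Q)\to V_i(Q)$ has homology in degrees $\ge(i+1)(m-1)$. Both claims follow.
\end{proof}

\begin{lemma}\label{excision}
For $n\ge2i$, restriction is a quasi-isomorphism
\[
V_i(\R)\to\holim_{\emptyset\ne S\subset\{0,\dots,n\}}V_i(K_S).
\]
\end{lemma}

\begin{proof}
By \eqref{points}, a diagram of complexity at most $i$ misses one of $J_0,\dots,J_n$. So the closed subsets $\sigma_i^\Gamma(K_{\{s\}})$ cover $\sigma_i^\Gamma(\R)$, and their intersections are the $\sigma_i^\Gamma(K_S)$. Mayer--Vietoris for a finite closed cover gives the assertion for $C_c(\sigma_i^\Gamma(-);\pi^*\D_\Gamma)$. It also holds for the constant term $C_c(\Gamma;\D_\Gamma)$, because the indexing poset is contractible. Now take fibres and pass to the colimit over $\Gamma$.
\end{proof}

\subsection{Comparing the spectral sequences}

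\begin{theorem}\label{tower}
There is an equivalence of towers of integral chain complexes
\[
V_i(\R)\;\simeq\;\Tot\ \tau_{\le i(m-1)}C_*(\Kons'_m(\bullet)),\qquad i\ge0.
\]
Under it, the map $C_*(\Emb_m)\to V_i(\R)$ corresponds to the map induced by evaluation.
\end{theorem}

\begin{proof}
For $S\ne\emptyset$, Lemma \ref{truncation} gives quasi-isomorphisms
\[
V_i(K_S)\longrightarrow\tau_{\le i(m-1)}V_i(K_S)\longleftarrow\tau_{\le i(m-1)}C_*(E(K_S)).
\]
They are natural in both $S$ and $i$, and they commute with the maps from $C_*(E(\R))$. Take the homotopy limit over non-empty $S\subset\{0,\dots,n\}$, and then over $n$. By Lemma \ref{excision}, the left side becomes $V_i(\R)$. By Theorem \ref{sinha}(2) and (3), the right side becomes the stated totalization. The map to it from $C_*(E(\R))$ is induced by restriction to punctured knots, which is the definition of evaluation.
\end{proof}

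\begin{theorem}\label{ss}
Let $m\ge3$ and let $A$ be an abelian group. For all $r\ge1$ there are isomorphisms
\[
{}^V\!E_r^{-i,\,j}(A)\;\cong\;{}^S\!E_{r(m-1)+1}^{\,j-mi,\ i(m-1)}(A),
\]
which carry $d_r$ to $d_{r(m-1)+1}$ and are compatible with passage to the next page. The same holds in homology. The limits of the two cohomology sequences are isomorphic as filtered groups over $H^*(\Emb_m;A)$.
\end{theorem}

\begin{proof}
By Lemma \ref{excision}, each totalization in Theorem \ref{tower} is reached at a finite stage. It therefore commutes with derived $\Hom(-,A)$ and $-\otimes A$. The truncations do too, since the homology of $\Kons'_m(p)$ is free.

Let $\mathcal A=|C^*(\Kons'_m(\bullet);A)|$ be the direct sum total complex of Sinha's bicomplex. Let $G_q\subset\mathcal A$ be the subcomplex consisting, in each column, of the cochains of degree less than $q$ and the cocycles of degree $q$. Theorem \ref{tower} identifies Vassiliev's filtered complex with
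\[
G_0\subset G_{m-1}\subset G_{2(m-1)}\subset\cdots,\qquad\textstyle\bigcup_qG_q=\mathcal A,
\]
compatibly with the maps to $C^*(\Emb_m;A)$. This proves the assertion about limits.

Let $F_p$ be the filtration of $\mathcal A$ by the columns $0,\dots,p$. An element $x$ of total degree $d$ lies in $G_q$ exactly when $x\in F_{q-d}$ and $dx\in F_{q-d-1}$. So $G$ is the d\'ecalage of $F$. By \cite[1.3.3--1.3.4]{Del}, its spectral sequence is that of $F$ shifted by one page: $E_s(G)\cong E_{s+1}(F)$ for $s\ge1$.

The inclusion $G_{q-1}\subset G_q$ is a quasi-isomorphism unless $m-1$ divides $q$. Page $r$ of the filtration $G_{i(m-1)}$ is therefore page $r(m-1)$ of $G$, and so page $r(m-1)+1$ of $F$. A class of complexity $i$ and total degree $j-i$ has $q=i(m-1)$ and $p=mi-j$. The argument in homology is the same.
\end{proof}

\subsection{Consequences}\label{consequences}

The first consequence was anticipated by Vassiliev \cite[Section 5.5]{Vas2} and Turchin \cite{Tur04}.

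\begin{corollary}
With coefficients in a commutative ring, Vassiliev's spectral sequence is multiplicative. Its first page is Sinha's second page with the shuffle product. The cup product of classes of orders at most $i$ and $j$, in any degrees, has order at most $i+j$.
\end{corollary}

\begin{proof}
The cup products in each column, combined with the shuffle map, define a product on $\mathcal A$. The evaluation map is multiplicative on cohomology, and $G_q\cdot G_{q'}\subset G_{q+q'}$.
\end{proof}

Next we compare with knots modulo immersions. Marino \cite{Mar} identifies the spectral sequence of $\Kons_m$ with that of the barycentric Fox--Neuwirth bicomplex.

Let $B^n=(S^{m-1})^{\binom n2}$ and $B'^n=(S^{m-1})^{\binom{n+1}2}$ be the ambient products of spheres of $\Kons_m(n)$ and $\Kons'_m(n)$. As cosimplicial spaces,
\[
B^\bullet=\Map_*\big((\Delta^2/\partial\Delta^2)_\bullet,S^{m-1}\big),\qquad
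B'^\bullet=\Map_*\big((\Delta^2/\Lambda^2_1)_\bullet,S^{m-1}\big).
\]
Indeed, the $n$-simplices other than the base point correspond to pairs $1\le a<b\le n$ in the first case, and to pairs $1\le a\le b\le n$ in the second. The square
\begin{equation}\label{square}
\begin{array}{ccc}
\Kons_m&\longrightarrow&\Kons'_m\\
\downarrow&&\downarrow\\
B&\longrightarrow&B'
\end{array}
\end{equation}
is homotopy cartesian in each degree $n$, since both rows are inclusions of the fibre over $(S^{m-1})^n$.

\begin{corollary}\label{summand}
The map $\Kons_m\to\Kons'_m\times B$ induces an isomorphism of spectral sequences from the second page on, with any coefficients. Hence, after the regrading of Theorem \ref{ss}, Vassiliev's spectral sequence is a direct summand of the barycentric Fox--Neuwirth spectral sequence.
\end{corollary}

\begin{proof}
The rings $H^*(\Kons'_m(n))$ and $H^*(B'^n)$ arise from $H^*(\Kons_m(n))$ and $H^*(B^n)$ by tensoring with $H^*((S^{m-1})^n)$. So there is an equivalence of simplicial objects
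\[
H^*(\Kons'_m)\otimes_{H^*(B')}H^*(B)\simeq H^*(\Kons_m).
\]
The simplicial ring $H^*(B')$ is the Loday construction of $H^*(S^{m-1})$ on the contractible pointed simplicial set $\Delta^2/\Lambda^2_1$. By homotopy invariance \cite{Pir}, its unit map from $\Z$ is a weak equivalence. After realization we may therefore tensor over $\Z$ instead. This is the required isomorphism on second pages. All the modules are free, so it holds with any coefficients. The base point of $B$ splits off the summand.
\end{proof}

\begin{corollary}
In the homology Vassiliev spectral sequence over $\Z_{(p)}$, the differential $d^r$ vanishes unless $p-1$ divides $r$.
\end{corollary}

\begin{proof}
Boavida de Brito and Horel \cite[Theorem D]{BH} prove that, over $\Z_p$, the homology sequence of $\Kons_m$ has non-zero differentials only on the pages $1+a(m-1)(p-1)$, $a\ge0$. Apply Corollary \ref{summand} and the faithful flatness of $\Z_p$ over $\Z_{(p)}$.
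\end{proof}

\begin{remark}
The computer calculation of \cite{MS} gives a non-zero differential $d^3$ from bidegree $(-6,8)$ to $(-9,10)$, for $\Kons'_3$ over $\F_2$. By Theorem \ref{ss}, this is Vassiliev's first differential, from complexity $4$ and degree $2$ to complexity $5$ and degree $1$.
\end{remark}

\begin{corollary}
Let $p$ be a prime. Put $\epsilon=1$ if $p=2$, and $\epsilon=2$ otherwise. If the Vassiliev sequence over $\F_p$ collapses at its first page in dimension $m$, then it does so in dimension $m+\epsilon$. The same holds for the Sinha sequence at its second page.
\end{corollary}

\begin{proof}
Use $\F_p$ coefficients, and let $b_i(m)$ be the total dimension of the homology of $V_i(\R)$. It is at most the sum of the total dimensions of the layers. Collapse means that equality holds for all $i$. By Lemma \ref{layers}, this sum is the same for $m$ and $m+\epsilon$. It therefore suffices to prove $b_i(m)\le b_i(m+\epsilon)$.

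Take an $i$-ample approximation $\Gamma=te+W\otimes\R^{m+\epsilon}$ with $e\in\R^m$. Let $\Z/p$ act on the last $\epsilon$ coordinates by a reflection or a rotation. Up to a shift, $V_i^\Gamma(\R)$ computes the compactly supported cohomology of the half-open mapping cylinder
\[
X=\Gamma\cup_\pi\big(\sigma_i^\Gamma(\R)\times[0,1)\big).
\]
This space is locally compact and finite-dimensional, and its fixed set is the corresponding cylinder in dimension $m$. The Smith inequality $\dim H_c^*(X^{\Z/p})\le\dim H_c^*(X)$ \cite[Chapter III]{Bor} proves the claim. Theorem \ref{ss} transfers it to the Sinha sequence.
\end{proof}

\section{The Limit for Classical Knots}

From now on $m=3$, and cochains have coefficients in a field $k$. Both spectral sequences come from exhaustive increasing filtrations, starting at zero, of
\[
\mathcal A=|C^*(\Kons'_3(\bullet))|.
\]
So both converge to $H^*(\mathcal A)$, and our task is to compute this algebra.

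We work in the $\infty$-category of $E_\infty$-algebras over $k$. For an augmented algebra $C$, write $\Sigma C=k\otimes_Ck$ for its suspension. We use the Eilenberg--Moore theorem in the following form: $C^*$ takes a homotopy pullback of spaces of finite type, over a simply connected base, to a pushout. In particular $\Sigma C^*(Y)\simeq C^*(\Omega Y)$ if $Y$ is simply connected of finite type.

\subsection{Double bar constructions}

For an abelian group $G$, let $\Poly(G)\subset k^G$ be the space of functions that vanish on a power of the augmentation ideal $I\subset k[G]$. If $T$ is a double loop space whose unit component $T^0$ has finite type, translation gives
\[
H^*(T)=k^{\pi_0T}\otimes H^*(T^0),\qquad\Poly^*(T)=\Poly(\pi_0T)\otimes H^*(T^0).
\]

\begin{lemma}\label{bar}
Let $W$ be a simply connected space of finite type. The natural map $\Sigma^2C^*(W)\to C^*(\Omega^2W)$ is injective on cohomology, with image $\Poly^*(\Omega^2W)$.
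\end{lemma}

\begin{proof}
Put $G=\pi_2W$. First suppose that $W=K(G,2)$. We must show that $P=k\otimes_{C^*(BG)}k$ has cohomology $\Poly(G)$, in degree zero. By the K\"unneth formula, we may assume that $G$ is infinite cyclic or cyclic of prime power order.
\begin{itemize}
\item If $G=\Z$, then $C^*(BG)$ is equivalent, as an associative algebra, to the exterior algebra on one class of degree one. Its bar construction lies in degree zero. The part of bar length at most $j$ is dual to $k[G]/I^{j+1}$ \cite{Sta}.
\item If the order of $G$ is invertible in $k$, both sides are $k$.
\item If $G$ is a $p$-group and $k$ has characteristic $p$, then $I$ is nilpotent. So $\Poly(G)=k^G$. Also $P\simeq k^G$, since the Eilenberg--Moore theorem holds when the fundamental group of the base acts nilpotently on the homology of the fibre \cite{Dw74}.
\end{itemize}

In general, let $\widetilde W$ be the fibre of $W\to K(G,2)$. Put $Y=\Omega\widetilde W$, which is simply connected. By Eilenberg--Moore, $C^*(K(G,2))\to C^*(W)\to C^*(\widetilde W)$ is a cofibre sequence of augmented algebras. Its continuation contains the cofibre sequence
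\[
C^*(Y)\to P\to\Sigma^2C^*(W).
\]
This maps to the cochains of the fibre sequence $\Omega^2W\to G\to Y$. The map in the statement is therefore the composite
\[
P\otimes_{C^*(Y)}k\longrightarrow k^G\otimes_{C^*(Y)}k\longrightarrow C^*(\Omega^2W).
\]
Since $Y$ is simply connected, a $C^*(Y)$-module $M$ with cohomology only in degree zero is a sum of copies of $k$. Thus $M\otimes_{C^*(Y)}k$ has cohomology $H^0(M)\otimes H^*(\Omega Y)$, naturally in $M$. The first arrow is then the inclusion of $\Poly(G)\otimes H^*(\Omega Y)$ in $k^G\otimes H^*(\Omega Y)$. The second is an isomorphism on cohomology, because $\Omega Y$ has finite type. It identifies the components of $\Omega^2W$ with $\Omega Y$ by means of paths in $Y$, that is, by translation.
\end{proof}

\subsection{Delooping the cochains}

Let $\OO$ be a multiplicative operad with $\OO(0)\simeq\OO(1)\simeq*$. Let $W_n(\OO)$ be the derived space of maps of $n$-truncated operads from the associative operad to $\OO$. Let
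\[
M_n(\OO)=\holim_{U\subsetneq\{1,\dots,n\}}\OO(U)
\]
be the matching object, formed using the maps that forget inputs. Define spaces under $\OO(n)$ by
\[
Y_{n,-1}(\OO)=M_n(\OO),\qquad Y_{n,j+1}(\OO)=\OO(n)\times_{Y_{n,j}(\OO)}\OO(n).
\]
Thus $Y_{n,j}(\OO)$ is the space of maps from $S^j$ to a fibre of $\OO(n)\to M_n(\OO)$. We use two published results, both natural in $\OO$ and valid for $n\ge2$.
\begin{enumerate}
\item[(D)] There are equivalences $\Tot_n\OO\simeq\Omega^2W_n(\OO)$, compatible as $n$ varies \cite{Tur14}.
\item[(L)] There is a homotopy pullback decomposition
\[
W_n(\OO)\simeq W_{n-1}(\OO)\times_{Y_{n,n-3}(\OO)}\OO(n),
\]
starting from $W_1(\OO)\simeq*$ \cite{GW}; see also \cite[Section 3.2]{BH}. It says that passing to arity $n$ amounts to extending a map from the boundary $S^{n-3}$ of the associahedron to its interior, over the matching object.
\end{enumerate}
Put $W_n=W_n(\Kons_3)$ and $W_n'=\fib(W_n\to W_2)$.

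For an $E_\infty$-algebra $R$ and a space $X$, put $X_R=\Map(C^*(X),R)$, as in \cite{Man}. On spaces of finite type, the functor $X\mapsto X_R$ preserves finite products and homotopy pullbacks over simply connected bases. Applying it to $\Kons_3$ therefore gives a multiplicative $\infty$-operad $(\Kons_3)_R$, contractible in arities $0$ and $1$. Statements (D) and (L) are homotopy invariant, so they apply to it.

\begin{lemma}\label{points-lemma}
The spaces $W_n$ and $W_n'$ are simply connected and of finite type. The comparison map $(W_n)_R\to W_n((\Kons_3)_R)$ is an equivalence for every $R$.
\end{lemma}

\begin{proof}
The constructions $M_n$, $Y_{n,j}$ and $W_n$ are homotopy limits of spaces of the operad. So they come with compatible comparison maps. We show that, for $\OO=\Kons_3$, they are all built by pullbacks over simply connected spaces of finite type. This proves that the comparison maps are equivalences.

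The fibre $F_n$ of $\Kons_3(n)\to M_n$ is the total fibre of the cube $U\mapsto\Conf_U(\R^3)$. For $n\ge2$ it has finite type and is $(n-1)$-connected. Indeed, the Fadell--Neuwirth fibrations identify it with the total fibre of the cube of wedges of at most $n-1$ copies of $S^2$. By the Hilton--Milnor theorem, the first homotopy group of this total fibre is generated by Whitehead products involving all $n-1$ spheres, and these have degree $n$.

Build $M_n$ by adjoining the subsets $U$ one at a time, in order of size. Each step is a pullback of $\Kons_3(U)\to M_{|U|}$, which has simply connected fibre. By induction, $M_n$ and all the intermediate limits are simply connected and of finite type.

For $j\ge0$, the space $Y_{n,j}$ fibres over $\Kons_3(n)$ with fibre $\Omega^jF_n$. It is therefore simply connected and of finite type for $j\le n-3$. Finally, by (L), the map $W_n\to W_{n-1}$ is a pullback over $Y_{n,n-3}$ with fibre $\Omega^{n-2}F_n$. This fibre is simply connected, which gives the assertions about $W_n$ and $W_n'$.
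\end{proof}

Let $\mathcal A_n$ be the colimit of the diagram $C^*(\Kons'_3(\bullet))$ over $\Delta_{\le n}^{\mathrm{op}}$, formed \emph{in $E_\infty$-algebras}. There is a canonical map $\mathcal A_n\to C^*(T_n)$. Geometric realizations and filtered colimits of algebras are computed on underlying complexes, so
\begin{equation}\label{colimit}
\mathcal A\simeq\colim_n\mathcal A_n.
\end{equation}

\begin{lemma}\label{deloop}
For $n\ge2$ there are equivalences $T_n\simeq\Omega^2W_n'$ and $\mathcal A_n\simeq\Sigma^2C^*(W_n')$. They identify $\mathcal A_n\to C^*(T_n)$ with the map of Lemma \ref{bar}.
\end{lemma}

\begin{proof}
By definition, $\Map(\mathcal A_n,R)=\Tot_n(\Kons'_3)_R$. The square \eqref{square} remains homotopy cartesian after applying $(-)_R$. For $n\ge2$, the descriptions of $B$ and $B'$ as mapping spaces give
\[
\Tot_nB'_R\simeq*,\qquad\Tot_nB_R\simeq\Tot_2B_R\simeq\Tot_2(\Kons_3)_R.
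\]
The last equivalence holds because $\Kons_3\to B$ is an isomorphism in degrees at most two. Consequently, naturally in $R$,
\begin{align*}
\Map(\mathcal A_n,R)
&\simeq\fib\big(\Tot_n(\Kons_3)_R\to\Tot_2(\Kons_3)_R\big)\\
&\simeq\Omega^2\fib\big((W_n)_R\to(W_2)_R\big)\\
&\simeq\Omega^2\big((W_n')_R\big)
\;=\;\Map(\Sigma^2C^*(W_n'),R).
\end{align*}
The second line uses (D) and Lemma \ref{points-lemma}. The third uses that $W_2\simeq S^2$ is simply connected. The Yoneda lemma now gives $\mathcal A_n\simeq\Sigma^2C^*(W_n')$.

The same chain of equivalences without $(-)_R$ gives $T_n\simeq\Omega^2W_n'$. The two chains are related by the natural maps $X\to X_k$. They therefore identify $T_n\to\Map(\mathcal A_n,k)$ with $\Omega^2W_n'\to\Map(\Sigma^2C^*(W_n'),k)$. These are adjoint to the two maps in the statement.
\end{proof}

\subsection{Identifying the limit}

\begin{theorem}\label{limit}
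Let $m=3$ and let $k$ be a field. The Vassiliev and Sinha cohomology spectral sequences converge to
\[
\colim_n\ \Poly^*(T_n;k)\;=\;\colim_n\ \Poly(\pi_0T_n)\otimes H^*(T_n^0;k).
\]
A class in $H^*(\Emb_3;k)$, of any degree, has finite Vassiliev order if and only if it is pulled back from a polynomial class on some $T_n$.
\end{theorem}

\begin{proof}
By Lemmas \ref{bar}, \ref{points-lemma} and \ref{deloop}, the canonical map $H^*(\mathcal A_n)\to H^*(T_n)$ is an isomorphism onto $\Poly^*(T_n)$. These maps are compatible as $n$ varies. So \eqref{colimit} computes $H^*(\mathcal A)$, which is the limit of both spectral sequences by Theorem \ref{ss}. By the same theorem, the classes of finite order form the image of the evaluation map $H^*(\mathcal A)\to H^*(\Emb_3)$. On $H^*(\mathcal A_n)$, that map is pullback along $\Emb_3\to T_n$.
\end{proof}

\begin{remark}
Every class on one component of $T_n$ extends to a translation-invariant class, which is polynomial. Hence, on any one component of $\Emb_3$, the classes that come from the Goodwillie--Weiss tower are exactly the restrictions of classes of finite order.
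\end{remark}

\begin{thebibliography}{99}
\bibitem{ALV} G. Arone, P. Lambrechts, I. Voli\'c, \emph{Calculus of functors, operad formality, and rational homology of embedding spaces}, Acta Math. 199 (2007).
\bibitem{BH} P. Boavida de Brito, G. Horel, \emph{Galois symmetries of knot spaces}, Compos. Math. 157 (2021); arXiv:2002.01470.
\bibitem{Bor} A. Borel et al., \emph{Seminar on Transformation Groups}, Ann. of Math. Studies 46, 1960.
\bibitem{Bou} A. K. Bousfield, \emph{On the homology spectral sequence of a cosimplicial space}, Amer. J. Math. 109 (1987).
\bibitem{Bre} G. Bredon, \emph{Sheaf Theory}, 2nd ed., Springer, 1997.
\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{Dw74} W. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology 13 (1974).
\bibitem{Dw75} W. Dwyer, \emph{Exotic convergence of the Eilenberg--Moore spectral sequence}, Illinois J. Math. 19 (1975).
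\bibitem{DH} W. Dwyer, K. Hess, \emph{Long knots and maps between operads}, Geom. Topol. 16 (2012).
\bibitem{Fol} J. Folkman, \emph{The homology groups of a lattice}, J. Math. Mech. 15 (1966).
\bibitem{GW} F. G\"oppl, M. Weiss, \emph{A spectral sequence for spaces of maps between operads}, Algebr. Geom. Topol. 24 (2024).
\bibitem{LTV} P. Lambrechts, V. Turchin, I. Voli\'c, \emph{The rational homology of spaces of long knots in codimension $>2$}, Geom. Topol. 14 (2010).
\bibitem{Man} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001).
\bibitem{Mar} A. Marino, \emph{A Fox--Neuwirth basis for the Sinha spectral sequence}, arXiv:2505.22958.
\bibitem{MS} A. Marino, P. Salvatore, \emph{Non collapse of the Sinha spectral sequence for knots in $\R^3$}, arXiv:2504.16785.
\bibitem{Mor} S. Moriya, \emph{Embedding calculus and Vassiliev spectral sequence}, arXiv:2509.23766.
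\bibitem{Pir} T. Pirashvili, \emph{Hodge decomposition for higher order Hochschild homology}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).
\bibitem{Sal} P. Salvatore, \emph{Knots, operads, and double loop spaces}, Int. Math. Res. Not. (2006).
\bibitem{Shi} B. Shipley, \emph{Convergence of the homology spectral sequence of a cosimplicial space}, Amer. J. Math. 118 (1996).
\bibitem{Sin06} D. Sinha, \emph{Operads and knot spaces}, J. Amer. Math. Soc. 19 (2006).
\bibitem{Sin09} D. Sinha, \emph{The topology of spaces of knots: cosimplicial models}, Amer. J. Math. 131 (2009).
\bibitem{Sta} J. Stallings, \emph{Quotients of the powers of the augmentation ideal in a group ring}, in Knots, Groups, and 3-Manifolds, Ann. of Math. Studies 84, 1975.
\bibitem{Tur04} V. Turchin, \emph{On the homology of the spaces of long knots}, arXiv:math/0105140.
\bibitem{Tur07} V. Turchin, \emph{On the other side of the bialgebra of chord diagrams}, J. Knot Theory Ramifications 16 (2007).
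\bibitem{Tur14} V. Turchin, \emph{Delooping totalization of a multiplicative operad}, J. Homotopy Relat. Struct. 9 (2014).
\bibitem{Vas} V. Vassiliev, \emph{Cohomology of knot spaces}, in Theory of Singularities and its Applications, Adv. Soviet Math. 1, 1990.
\bibitem{Vas2} V. Vassiliev, \emph{Topology of two-connected graphs and homology of spaces of knots}, arXiv:math/9707212.
\bibitem{Vol} I. Voli\'c, \emph{Finite type knot invariants and the calculus of functors}, Compos. Math. 142 (2006).
\bibitem{ZZ} G. Ziegler, R. \v{Z}ivaljevi\'c, \emph{Homotopy types of subspace arrangements via diagrams of spaces}, Math. Ann. 295 (1993).
\end{thebibliography}

\end{document}
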